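# The approximate duality conjecture and a near-polynomial Bogolyubov theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the approximate duality conjecture of Ben-Sasson and Ron-Zewi in its sharp form. If the inner product has bias at least $\varepsilon$ on $A\times B\subseteq\mathbb F_2^n\times\mathbb F_2^n$, then it is constant on a subrectangle of density $2^{-O(\sqrt{n\log(1/\varepsilon)})}$. The proof rests on a new inverse theorem for convolution powers in groups of bounded exponent. We also show that, for each fixed $\epsilon>0$, a bounded sumset of a set of density $\alpha$ in $\mathbb F_2^n$ contains a subspace of codimension $O(\log^{1+\epsilon}(2/\alpha))$. Finally, matching vector families in $(\mathbb Z/q\mathbb Z)^n$ have size at most $2^{O_q(\sqrt n)}$.

## 1. Results

Fix an integer $q\ge2$. Throughout, a *group* is a finite abelian group $G$ with $qG=0$, and a *measure* is a probability mass function. We write $\widehat G$ for the character group, $\widehat\mu(\chi)=\sum_x\mu(x)\chi(x)$, and $\pi_V$ for the quotient map by a subgroup $V$. Norms use counting measure and logarithms are natural. Constants depend only on $q$ unless stated otherwise.

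### Approximate duality

Suppose $A,B\subseteq\mathbb F_2^n$ satisfy $|\mathbb E_{a\in A,b\in B}(-1)^{\langle a,b\rangle}|\ge\varepsilon$. The approximate duality conjecture of Ben-Sasson and Ron-Zewi [2], in the form stated by Lovett [10, Conjecture 3.3], asserts that $\langle a,b\rangle$ is constant on a subrectangle of relative density $2^{-O(\sqrt{n\log(1/\varepsilon)})}$. Vectors of a suitable fixed Hamming weight show that this would be optimal [10].

The best previous bound, even for constant $\varepsilon$, was $2^{-O(n/\log n)}$. Ben-Sasson, Lovett and Ron-Zewi [1] derived it, for $\varepsilon\ge2^{-\sqrt n}$, from the polynomial Freiman–Ruzsa (PFR) conjecture. PFR was later proved by Gowers, Green, Manners and Tao [6, 7]. We prove the approximate duality conjecture for all $\varepsilon$ and all $q$.

**Theorem 1.** *Let $\mu,\nu$ be measures on $G,\widehat G$ with $|\mathbb E_{x\sim\mu,\chi\sim\nu}\chi(x)|\ge\varepsilon>0$. There are $A\subseteq G$ and $B\subseteq\widehat G$ such that $\chi(x)$ is constant on $A\times B$ and*
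$$\mu(A)\nu(B)\ge\exp\Big(-C\sqrt{\log|G|\,\log(1/\varepsilon)}\Big).$$

### Bogolyubov's theorem

Let $A\subseteq\mathbb F_2^n$ have density $\alpha$, and put $d=\log(e/\alpha)$. The polynomial Bogolyubov conjecture asks for a subspace of codimension $O(d)$ in a bounded sumset of $A$.

Sanders [15] obtained codimension $O(d^4)$ in $4A$. Fei [5] and Hosseini, Kelley and Lovett [8] improved this to $O(d^3)$. The best previous bound for any fixed number of summands was $O(d^2)$, due to [8] and to Polcyn, Reiher and Schoen [13]. We obtain every exponent greater than $1$.

**Theorem 2.** *There is an integer $C$ with the following property. Let $A\subseteq G$ have density $\alpha>0$, put $d=\log(e/\alpha)$, and let $j\ge1$ be an integer. Then, with $m=Cj$, the set $mA-mA$ contains a subgroup of index at most $\exp(Cd^{1+1/j})$.*

In particular, $O(\log 2d)$ summands give index $e^{O(d)}$. The polynomial Bogolyubov conjecture itself is not settled here.

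### Matching vector families

A matching vector family of size $K$ consists of vectors $u_1,\dots,u_K,v_1,\dots,v_K\in(\mathbb Z/q\mathbb Z)^n$ such that $\langle u_i,v_j\rangle=0$ exactly when $i=j$.

For a general fixed modulus, the best previous bound was $2^{O(n/\log n)}$, due to Bhowmick, Dvir and Lovett [3] together with [7]. When the inner products take only three values, Saraogi [16] proved $2^{O(\sqrt{n\log n})}$. As reported in [16], Aggarwal and Obremski obtained the same bound independently.

**Theorem 3.** *Every matching vector family in $(\mathbb Z/q\mathbb Z)^n$ has size at most $\exp(C\sqrt n)$.*

Thus matching vector codes with a fixed modulus, which encode $K$ symbols into $q^n$ symbols, have length $\exp(\Omega(\log^2K))$.

### The method

Our starting point is the scheme behind Zhao's bound for Oddtown modulo composite numbers [17], which combines [1, 3] with [7] and [11]. Bias persists under repeated addition, so PFR can be applied to an iterated sum. One then reduces rank geometrically and adds up the losses.

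That scheme finds a sum with small doubling by pigeonholing, so $k$ summands gain only a factor $\log k$. The following theorem gains a factor $k$.

**Theorem 4.** *There is a constant $C_0$ such that, for every measure $\mu$ on $G$ and every integer $k\ge1$, some coset $S$ of a subgroup satisfies*
$$\frac{\mu(S)^k}{|S|}\ge\|\mu^{*k}\|_\infty^{C_0}.$$

This is optimal up to the value of $C_0$, since every coset satisfies $\mu(S)^k/|S|\le\|\mu^{*k}\|_\infty$.

To prove it, we condition $k$ samples from $\mu$ on their sum. This gives an exchangeable tuple with constant sum. We show that its total correlation per coordinate can be halved, at a cost proportional to that same quantity, and then iterate.

Several ideas are borrowed. The array in Lemma 3.3 is from [7]. That entropy becomes nearly additive in a suitable quotient was shown, for independent summands in $\mathbb F_2^n$, by Cohen and Zakharov [4]; see also Park [12]. Conditioning on some coordinates to decorrelate the others is correlation rounding, as in [14]. The only nonelementary results we use are the two quoted in Section 2.3.

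## 2. Entropy preliminaries

Random variables take finitely many values. We write $H$, $I$ and $D(\cdot\|\cdot)$ for entropy, mutual information and relative entropy.

### 2.1 Total correlation

For $X=(X_1,\dots,X_k)$, put
$$\mathrm{TC}(X\mid U)=\sum_iH(X_i\mid U)-H(X\mid U)\ge0.$$
This does not increase if coordinates are merged or deleted, or if an independently randomized map is applied to each coordinate. Expanding the definitions gives
$$\mathrm{TC}(X_B)+I(X_B;X_{B^c})\le \mathrm{TC}(X),\tag{2.1}$$
$$\mathrm{TC}(X\mid U)+\sum_iI(X_i;U)=\mathrm{TC}(X)+I(X;U).\tag{2.2}$$

If $X$ is exchangeable, the numbers $\beta_a=I(X_{a+1};X_1,\dots,X_a)$, for $0\le a<k$, are nondecreasing and sum to $\mathrm{TC}(X)$. Hence
$$\beta_a\le\frac{\mathrm{TC}(X)}{k-a},\qquad
\mathrm{TC}(X_1,\dots,X_l\mid a\text{ other coordinates})=\sum_{i=0}^{l-1}(\beta_{a+i}-\beta_a).\tag{2.3}$$
Conditional versions of these facts follow by averaging.

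If $\sum_iX_i$ is constant, a partial sum over $B$ is a function both of $X_B$ and of $X_{B^c}$. Then (2.1) gives
$$H\Big(\sum_{i\in B}X_i\Big)\le \mathrm{TC}(X).\tag{2.4}$$

### 2.2 Two functionals

Let $Y$ be group-valued, let $\omega$ be another random variable, and let $\theta>0$. Define
$$H_\theta(Y\mid\omega)=\min_V\big\{H(\pi_VY\mid\omega)+\theta\,\mathbb E\log|V|\big\},$$
where the subgroup $V$ is a function of $\omega$. This quantity is at most $H(Y\mid\omega)$ and is nondecreasing in $\theta$. Further conditioning cannot increase it, and conditioning on independent randomness does not change it.

A *container* for $Y$ is a random coset $S$ with $Y\in S$ almost surely. The underlying subgroup may also be random. Define
$$F_\theta(Y\mid\omega)=\min_S\big\{I(Y;S\mid\omega)+\theta\,\mathbb E\log|S|\big\}.$$
The minimum is over all conditional laws of a container given $(Y,\omega)$, and it exists by compactness. We always generate a minimizer from $(Y,\omega)$ using fresh randomness.

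Both functionals are averages, over the values of $\omega$, of their unconditional versions. We use four properties of $F_\theta$.

* **(F1)** $F_\theta(Y\mid\omega)\le H(Y\mid\omega)$. Translating $Y$ by a function of $\omega$ does not change $F_\theta(Y\mid\omega)$.
* **(F2)** $F_\theta(Y\mid\omega,E)\le F_\theta(Y\mid\omega)\le F_\theta(Y\mid\omega,E)+I(Y;E\mid\omega)$.
* **(F3)** $F_\theta(Y_1\mid\omega)\le F_\theta((Y_1,Y_2)\mid\omega)\le F_\theta(Y_1\mid\omega)+F_\theta(Y_2\mid\omega)$.
* **(F4)** If $V$ is determined by $\omega$, then $F_\theta(Y\mid\omega)\le F_\theta(\pi_VY\mid\omega)+\theta\,\mathbb E\log|V|$.

For (F1), use singletons and translates. For (F2), keep the same container and use the chain rule. For (F3), take projections and products of containers. For (F4), take preimages.

For any measure $\mu$ and any container $S$ for $Y$,
$$\mathbb E\log\frac1{\mu(S)}\le D(Y\|\mu)+I(Y;S).\tag{2.5}$$
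Indeed, the right side is the average of $D((Y\mid S=s)\|\mu)$, and a law supported on $s$ has relative entropy at least $\log(1/\mu(s))$.

### 2.3 The input from additive combinatorics

Put $d[X;Y]=H(X'-Y')-\frac12H(X)-\frac12H(Y)$, where $X',Y'$ are independent copies of $X,Y$. Let $U_K$ be uniform on $K$.

**Entropic PFR** [7, Theorem 1.3]. *For $G$-valued $X,Y$, there is a subgroup $K$ with $d[X;U_K]=O(d[X;Y])$.*

**Entropic Balog–Szemerédi–Gowers** [6, Lemma A.2]. *For jointly distributed $G$-valued $X,Y$ and $Z=X+Y$,*
$$\mathbb E_{z\sim Z}\,d[(X\mid Z=z);(Y\mid Z=z)]\le3I(X;Y)+2H(Z)-H(X)-H(Y).$$

**Lemma 2.1.** *Suppose $T_1+T_2+T_3=0$, and put $\gamma=\sum_{a<b}I(T_a;T_b)$. Then $T_1$ has a container $S$ with*
$$I(T_1;S)=O(\gamma),\qquad \mathbb E\log|S|\le H(T_1)+O(\gamma).$$

*Proof.* All three pairs $(T_a,T_b)$ have the same joint entropy. So the right side of the Balog–Szemerédi–Gowers inequality for $(T_1,T_2)$ equals $\gamma$. PFR then gives subgroups $K_z$ with
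$$\mathbb E_{z\sim T_3}\,d[(T_1\mid T_3=z);U_{K_z}]=O(\gamma).$$

For $X$ independent of $U_K$, we have $H(X-U_K)=H(\pi_KX)+\log|K|\ge H(X)$. Thus both $H(\pi_KX)$ and $\log|K|-H(X)$ are at most $2d[X;U_K]$.

Take $S=T_1+K_{T_3}$. The size bound follows, and $I(T_1;S)\le I(T_1;T_3)+H(S\mid T_3)=O(\gamma)$. ∎

## 3. Two inequalities for exchangeable sums

The error term $\delta$ below measures how much entropy a linear form loses when we reveal other variables and take a quotient.

**Proposition 3.1.** *There are an integer $N\ge q^2$ and $\eta>0$, depending only on $q$, with the following property. Let $Z_1,\dots,Z_{2N}$ be exchangeable $G$-valued variables and let $0<\theta\le1$. Write $\Sigma_n=Z_1+\dots+Z_n$, and $L_c=\sum_{i\le N}c_iZ_i$ for $c\in(\mathbb Z/q\mathbb Z)^N$. Put*
$$\delta=\theta H(Z_1)+\sum_c\big[H(L_c)-H_{\theta^2}(L_c\mid Z_{N+1},\dots,Z_{2N})\big].$$
*Then*
$$H(Z_1)\le\tfrac23H(\Sigma_q)+O(\delta),\tag{3.1}$$
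$$\eta F_\theta(Z_1\mid\Sigma_q)\le2qH(\Sigma_q)-q^2H(Z_1)-H(\Sigma_{q^2})+O(\delta).\tag{3.2}$$

We choose $N$ at the end of the proof. Until then, constants in error terms may depend on $N$.

Every summand in $\delta$ is nonnegative. In particular $I(Z_1;Z_{N+1},\dots,Z_{2N})\le\delta$, so
$$\mathrm{TC}(Z_1,\dots,Z_N)\le N\delta.\tag{3.3}$$

Next, let $Y$ be a tuple of $a\le N$ linear forms in $Z_B$, where $B\subseteq[N]$. Let $E$ be a function of $Z_{[N]\setminus B}$ and independent randomness, and let $K\le G^a$ be determined by $E$. Then
$$H(Y\mid\pi_KY,E)=O(\delta+\theta^2\mathbb E\log|K|).\tag{3.4}$$
To see this, let $L$ be a coordinate of $Y$ and let $V$ be the corresponding projection of $K$. Given $E$, the variable $\pi_KY$ determines $\pi_VL$. By exchangeability and the definition of $\delta$,
$$H(L\mid\pi_VL,E)\le H(L)-H(\pi_VL\mid E)\le\delta+\theta^2\mathbb E\log|V|.$$
Summing over the coordinates proves (3.4).

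A *node of size $n$* is a pair $W=(Y\mid\omega)$, where $Y$ is a tuple of at most $n$ linear forms in $Z_1,\dots,Z_n$, and $\omega$ is any function of these variables. Write
$$H(W)=H(Y\mid\omega),\qquad \rho(W)=F_\theta(Y\mid\omega).$$

If $qn\le N$, evaluate the node on $q$ disjoint sets of $n$ variables, obtaining $(Y_i,\omega_i)$ for $1\le i\le q$. Put $\Omega=(\omega_1,\dots,\omega_q)$ and $Y^+=\sum_iY_i$. Define two nodes of size $qn$ by
$$W^+=(Y^+\mid\Omega),\qquad W^-=\big((Y_1,\dots,Y_q)\mid\Omega,Y^+\big).$$
Put $\Delta(W)=H(W^-)$. Then
$$\rho(W^-)\le\Delta(W),\qquad H(W^+)+\Delta(W)\le qH(W).\tag{3.5}$$

**Lemma 3.2.** *If $W$ has size at most $N/q$, then*
$$\rho(W^+)+\Delta(W)\le q\rho(W)+O(\delta).$$

*Proof.* Generate optimal containers $S_i$ for $(Y_i\mid\omega_i)$ by the same rule, with independent randomness, and write $\mathbf S=(S_1,\dots,S_q)$. Let $K_i$ be the subgroup underlying $S_i$. Put $K_{<i}=\sum_{j<i}K_j$ and $K_{\le i}=K_{<i}+K_i$. Since $\theta\,\mathbb E\log|K_i|\le\rho(W)\le NH(Z_1)$, we have
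$$\theta^2\mathbb E\log|K_{<i}|=O(\delta).$$

The chain rule gives
$$H(Y^+\mid\Omega,\mathbf S)=\sum_{i=1}^qH(\pi_{K_{<i}}Y^+\mid\pi_{K_{\le i}}Y^+,\Omega,\mathbf S).$$
Let $E_i$ consist of the $Z$-variables and containers of all copies other than the $i$th. The triple $(\omega_i,S_i,E_i)$ determines the conditioning in the $i$th term. That term is therefore at least
$$\begin{aligned}
H(\pi_{K_{<i}}Y_i\mid\omega_i,S_i,E_i)
&\ge H(Y_i\mid\omega_i,S_i,E_i)-H(Y_i\mid\pi_{K_{<i}}Y_i,E_i)\\
&\ge H(Y_i\mid\omega_i,S_i)-O(\delta),
\end{aligned}$$
by (3.3) and (3.4).

Now use $S_1+\dots+S_q$ as a container for $Y^+$. This gives
$$\begin{aligned}
\rho(W^+)&\le H(W^+)-qH(Y_1\mid\omega_1,S_1)+q\theta\,\mathbb E\log|S_1|+O(\delta)\\
&=H(W^+)-qH(W)+q\rho(W)+O(\delta).
\end{aligned}$$
Apply (3.5). ∎

**Lemma 3.3.** *There is $\eta\in(0,\frac12]$, depending on $q$ but not on $N$, such that every node $W$ of size at most $N/q^2$ satisfies*
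$$q\Delta(W)+2\eta\rho(W^-)\le\Delta(W^+)+\Delta(W^-)+O(\delta).$$

*Proof.* Evaluate $W$ on $q^2$ disjoint sets of variables, obtaining $(Y_{ij},\omega_{ij})$ for $i,j\in\mathbb Z/q\mathbb Z$. These $q^2$ cells are exchangeable. Let $\mathbf Y$ and $\Omega$ be the two arrays. Let $R$ and $C$ be the tuples of row and column sums of $\mathbf Y$, and let $\Sigma$ be its total sum. Put $\gamma=I(R;C\mid\Omega,\Sigma)$. Then
$$\begin{aligned}
\Delta(W^+)+\Delta(W^-)&=H(R\mid\Omega,\Sigma)+H(\mathbf Y\mid\Omega,R,C)\\
&=\gamma+H(\mathbf Y\mid\Omega,C)\\
&\ge\gamma+q\Delta(W)-O(\delta).
\end{aligned}\tag{3.6}$$
The last step applies (3.3) to the $q$ columns.

Set
$$T_1=\sum_{i,j}iY_{ij},\qquad T_2=\sum_{i,j}jY_{ij},\qquad T_3=-\sum_{i,j}(i+j)Y_{ij}.$$
These are well defined because $qG=0$, and they sum to zero. Since $T_1$ is a function of $R$ and $T_2$ is a function of $C$, we have $I(T_1;T_2\mid\Omega,\Sigma)\le\gamma$. Any two of $i,j,-i-j$ parametrize the cells bijectively, so exchangeability gives the same bound for the other two pairs.

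Apply Lemma 2.1 for each value of $(\Omega,\Sigma)$. Since $\theta H(T_1)\le N\delta$, we get
$$F_\theta(T_1\mid\Omega,\Sigma)\le C'\gamma+O(\delta),\tag{3.7}$$
where $C'$ depends only on $q$.

Let $Q$ consist of the cell $(1,0)$ and $q-1$ cells of row $0$. Write $\omega_Q$ for their conditioning variables, $\Sigma_Q$ for their sum, and $E$ for the $Z$-variables underlying all the other cells. Then $T_1-Y_{10}$ is a function of $E$, and $(\omega_Q,\Sigma_Q,E)$ determines $(\Omega,\Sigma)$. Using symmetry, (F1)–(F3) and (3.3),
$$\begin{aligned}
\rho(W^-)&\le qF_\theta(Y_{10}\mid\omega_Q,\Sigma_Q)\\
&\le qF_\theta(T_1\mid\omega_Q,\Sigma_Q,E)+O(\delta)\\
&\le qF_\theta(T_1\mid\Omega,\Sigma)+O(\delta).
\end{aligned}$$
Combine this with (3.6) and (3.7). ∎

*Proof of Proposition 3.1.* Put $\kappa_r=q\,(q/(q+\eta))^r$. Let $r_*$ be the least $r$ with $\kappa_r\le\eta$, and fix $N=q^{r_*+2}$. We claim that, for $0\le r\le r_*$,
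$$\Delta(W)\le\kappa_r\rho(W)+O(\delta)\quad\text{for all nodes of size at most }N/q^{r+1}.\tag{3.8}$$

Lemma 3.2 gives the case $r=0$. Suppose (3.8) holds for some $r<r_*$, so that $\kappa=\kappa_r>\eta$. Let $W$ have size at most $N/q^{r+2}$. Apply Lemma 3.3, then (3.8) for $W^\pm$, then Lemma 3.2 and (3.5):
$$\begin{aligned}
q\Delta(W)&\le\kappa\rho(W^+)+(\kappa-\eta)\rho(W^-)+O(\delta)\\
&\le\kappa\big(q\rho(W)-\Delta(W)\big)+(\kappa-\eta)\Delta(W)+O(\delta).
\end{aligned}$$
Rearranging proves (3.8) for $r+1$.

Now let $W$ be $Z_1$ with no conditioning. By (3.3) and (3.5),
$$\Delta(W)\ge qH(Z_1)-H(\Sigma_q)-O(\delta),\qquad
\Delta(W^+)\le qH(\Sigma_q)-H(\Sigma_{q^2}).\tag{3.9}$$
By (3.8), $\Delta(W)\le\frac12H(Z_1)+O(\delta)$. Since $q\ge2$, this proves (3.1).

Also $\Delta(W^-)\le\eta\rho(W^-)+O(\delta)$ by (3.8). Lemma 3.3 therefore gives
$$\eta\rho(W^-)\le\Delta(W^+)-q\Delta(W)+O(\delta).$$
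By (F3), $F_\theta(Z_1\mid\Sigma_q)\le\rho(W^-)$. Now (3.2) follows from (3.9). ∎

## 4. The inverse theorem

**Proposition 4.1.** *There is a constant $M\ge1$ with the following property. Let $k\ge M$ be a power of $q$. Let $X=(X_1,\dots,X_k)$ be an exchangeable $G$-valued tuple with constant sum and with $h=\mathrm{TC}(X)>0$. Then there are*

* *a power $l$ of $q$ with $k/M\le l<k$,*
* *a function $U$ of $X_{l+1},\dots,X_k$ and independent randomness,*
* *a subgroup $K$ determined by $U$, with $\mathbb E\log|K|\le Mh$,*

*such that $U$ determines $\pi_K(X_1+\dots+X_l)$ and*
$$\frac1l\,\mathrm{TC}(\pi_KX_1,\dots,\pi_KX_l\mid U)\le\frac h{2k}.$$

*Proof.* Let $j_0$ be the least integer with $q^{j_0}\ge8N$. We will choose a large constant $J$, and then $M$ large in terms of $J$. **Implied constants in this proof do not depend on $J$.**

Put $\theta=q^{-2J}$ and $m_j=k/q^j$. Let $Z_a^j$ be the sum of the $a$th block of $m_j$ consecutive coordinates of $X$. By (2.4), $H(Z_a^j)\le h$. For $j_0\le j\le J$, the first $2N$ blocks lie among the first $k/4$ coordinates. Let $R_p$ denote the last $p$ coordinates, where $0\le p\le3k/4$.

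**Step 1: conditioning and taking a quotient.** For $j_0\le j\le J$ and $c\in(\mathbb Z/q\mathbb Z)^N$, put $L_{j,c}=\sum_{a\le N}c_aZ_a^j$. For integers $i\ge0$, define
$$\lambda_i=\theta^2\Big(\frac{\theta}{JNq^N}\Big)^i,\qquad g_{j,c}(p,i)=H_{\lambda_i}(L_{j,c}\mid R_p).$$
Each $g_{j,c}$ takes values in $[0,Nh]$ and is nonincreasing in both arguments.

Fix $p\le k/2$ and $i$. Let $V$ be the sum, over all $j$ and $c$, of minimizing subgroups for $g_{j,c}(p,i)$. It is determined by $R_p$. Write $\pi=\pi_V$. Then
$$H(\pi L_{j,c}\mid R_p)\le g_{j,c}(p,i),\qquad \lambda_{i+1}\mathbb E\log|V|\le\theta h.\tag{4.1}$$

Define the following functions of $(p,i)$:
$$f_j=H(\pi Z_1^j\mid R_p)\quad(j_0-2\le j\le J),$$
$$b_j=F_\theta(\pi Z_1^j\mid R_p,\pi Z_1^{j-1})\quad(j_0\le j\le J).$$
Given $R_p$, the variables $\pi Z_1^j,\dots,\pi Z_{2N}^j$ are exchangeable. Apply Proposition 3.1 to them and average over $R_p$. Writing $\delta_j$ for the average error term, we obtain, for $j_0\le j\le J$,
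$$f_j\le\tfrac23f_{j-1}+O(\delta_j),\tag{4.2}$$
$$\eta b_j\le2qf_{j-1}-q^2f_j-f_{j-2}+O(\delta_j).\tag{4.3}$$

To bound $\delta_j$, reveal all $Nm_j$ coordinates in blocks $N+1,\dots,2N$, lower the parameter $\theta^2$ to $\lambda_{i+1}$, and lift subgroups of $G/V$ to $G$. By (4.1) and exchangeability,
$$H_{\theta^2}(\pi L_{j,c}\mid R_p,\pi Z_{N+1}^j,\dots,\pi Z_{2N}^j)\ge g_{j,c}(p+Nm_j,i+1)-\theta h.$$
Therefore
$$\delta_j\le\sum_c\big[g_{j,c}(p,i)-g_{j,c}(p+Nm_j,i+1)\big]+O(\theta h).\tag{4.4}$$

**Step 2: making the errors summable.** Put $P=\lfloor k/4\rfloor$. For $t=0,1$, let $\langle\cdot\rangle_t$ denote the average over the integer box
$$tP\le p<(t+1)P,\qquad t/\theta\le i<(t+1)/\theta.$$
Telescoping (4.4) in each variable and using monotonicity gives
$$\langle\delta_j\rangle_t\le\Big(\frac{Nm_j}P+\theta\Big)\sum_cg_{j,c}(tP,t/\theta)+O(\theta h).\tag{4.5}$$

In particular $\langle\delta_j\rangle_0=O(q^{-j}h)$. Iterating (4.2) gives $\langle f_j\rangle_0=O((2/3)^jh)$. For every $(p,i)$ in the first box, (4.1) gives
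$$g_{j,c}(P,1/\theta)\le g_{j,c}(p,i+1)\le Nf_j+\theta h.$$
Averaging, we find $g_{j,c}(P,1/\theta)=O((2/3)^jh)$. A second use of (4.5) now yields
$$\langle\delta_j\rangle_1=O\big(q^{-j}(2/3)^jh\big).\tag{4.6}$$

**Step 3: finding a good scale.** Put $\varphi_j=q^j\langle f_j\rangle_1/h$ and $\psi_j=q^j\langle b_j\rangle_1/h$. By (4.3) and (4.6),
$$(\varphi_j-\varphi_{j-1})+\eta q^{-2}\psi_j\le(\varphi_{j-1}-\varphi_{j-2})+O((2/3)^j).$$
The differences $\varphi_j-\varphi_{j-1}$ are nonnegative, because $f_{j-1}\le qf_j$. The initial values $\varphi_{j_0-2}$ and $\varphi_{j_0-1}$ are $O(1)$. Summing the inequality therefore gives
$$\varphi_j=O(j),\qquad\sum_{j=j_0}^J\psi_j=O(1).$$

By comparison with the harmonic series, some $j\in[j_0,J]$ has $\psi_j=O(1/(j\log J))$. Fix this $j$, and write $m=m_j$ and $s=h/k$. By Markov's inequality we can fix $(p,i)$ in the second box so that
$$f_{j-1}=O(jms),\qquad b_j=O\Big(\frac{ms}{j\log J}\Big).\tag{4.7}$$

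**Step 4: passing to a shorter tuple.** Let $\Omega=(R_p,\pi Z_1^{j-1})$. Given $\Omega$, the variables $X_1,\dots,X_{qm}$ are exchangeable. By (2.2), (2.3) and (4.7),
$$\mathrm{TC}(X_1,\dots,X_{qm}\mid\Omega)\le4qms+f_{j-1}=O(jms).$$
So the nondecreasing sequence $\beta_a=I(X_{a+1};X_1,\dots,X_a\mid\Omega)$ is $O(js)$ for $a\le3m/2$.

Choose a power $w\ge2$ of $q$, with $w=O(j)$ and $w/j$ sufficiently large. Put $l=m/w$, which is a power of $q$ if $M$ is large enough. Among the $\lfloor w/2\rfloor$ consecutive intervals of length $l$ starting at $m$, there is one, $[a,a+l]\subseteq[m,3m/2]$, with $\beta_{a+l}-\beta_a\le s/4$. Put $E=(X_{l+1},\dots,X_{l+a})$. By (2.3),
$$\mathrm{TC}(X_1,\dots,X_l\mid\Omega,E)\le ls/4.$$
Since $w=O(j)$, the second bound in (4.7) gives $b_j\le ls/4$ once $J$ is a large enough constant. This fixes $J$.

Let $S\subseteq G/V$ be an optimal container for $(\pi Z_1^j\mid\Omega)$. Put $U=(\Omega,E,S)$, and let $K\le G$ be the preimage of the subgroup underlying $S$. We check the required properties.

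The sum of all the $X_i$ is constant and $l\le m$. So $Z_1^j$ and $Z_1^{j-1}$ are functions of $X_{l+1},\dots,X_k$, and $U$ has the required form.

The pair $(\Omega,S)$ determines $\pi_K(X_1+\dots+X_m)$, and $E$ includes $X_{l+1},\dots,X_m$. So $U$ determines $\pi_K(X_1+\dots+X_l)$.

Since $S$ is generated from $(\pi Z_1^j,\Omega)$ with fresh randomness, (2.2) gives
$$\mathrm{TC}(X_1,\dots,X_l\mid U)\le ls/4+I(\pi Z_1^j;S\mid\Omega)\le ls/4+b_j\le ls/2.$$
Applying $\pi_K$ to the coordinates cannot increase this.

Finally, $\mathbb E\log|K|\le\theta h/\lambda_{2/\theta}+b_j/\theta$, and $k/l=q^jw=O(Jq^J)$. So both $\mathbb E\log|K|/h$ and $k/l$ are bounded in terms of $q$ and $J$. Choose $M$ accordingly. ∎

*Proof of Theorem 4.* We first show that every exchangeable tuple $X$ with constant sum, whose length $k$ is a power of $q$, satisfies
$$F_\theta(X_1)\le\frac{4M\,\mathrm{TC}(X)}k\qquad(0<\theta\le1/k).\tag{4.8}$$
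We use induction on $k$, simultaneously for all groups. Put $h=\mathrm{TC}(X)$. If $k<M$ or $h=0$, use $F_\theta(X_1)\le H(X_1)\le h$.

Otherwise apply Proposition 4.1. Given $U$, the first $l$ coordinates remain exchangeable. By (2.1) and (2.2),
$$l\,I(X_1;U)\le \mathrm{TC}(X_1,\dots,X_l)+I(X_1,\dots,X_l;U)\le h.$$
Use (F2), (F4) and the induction hypothesis for each value of $U$:
$$F_\theta(X_1)\le I(X_1;U)+\theta\,\mathbb E\log|K|+F_\theta(\pi_KX_1\mid U)
\le\frac{Mh}k+\frac{Mh}k+4M\frac h{2k}.$$
This proves (4.8).

Now let $k$ be arbitrary and write $\|\mu^{*k}\|_\infty=e^{-h}$. Let $k'$ be the largest power of $q$ not exceeding $k$. Some $x$ has $\mu^{*k'}(x)\ge e^{-h}$. Let $X$ have law $\mu^{\otimes k'}$ conditioned on the sum being $x$. Then
$$\mathrm{TC}(X)+k'D(X_1\|\mu)=D(X\|\mu^{\otimes k'})\le h.$$
By (4.8) with $\theta=1/k'$, and (2.5), some container $S$ for $X_1$ satisfies
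$$\mathbb E\Big[k'\log\frac1{\mu(S)}+\log|S|\Big]\le4Mh.$$
Choose a value of $S$ for which the bracket is at most $4Mh$. Since $k\le qk'$, the theorem holds with $C_0=4Mq$. ∎

## 5. Approximate duality

We first sharpen the bound on the size of the coset in Theorem 4. Write $\check\mu(x)=\mu(-x)$.

**Lemma 5.1.** *There is a constant $k_0$ with the following property. Let $n=\log|G|$ and $k\ge k_0$. If $\|\mu^{*k}\|_2^2\ge e^{-0.6n}$, then some coset $S$ has $\log|S|\le0.7n$ and $\mu(S)\ge e^{-O(n/k)}$.*

*Proof.* Put $p_r=(\mu*\check\mu)^{*r}$ and $h(r)=-\log p_r(0)$. The function $h$ is nondecreasing, $h(k)\le0.6n$, and $p_r$ attains its maximum at $0$.

Let $L$ be a large constant and $k_0=3^L$. One of the numbers $r=3^i\lfloor k/3^L\rfloor$, for $0\le i<L$, satisfies $h(3r)-h(r)\le n/L$.

Let $(T_1,T_2,T_3)$ have law $p_r^{\otimes3}$ conditioned on the sum being zero. Put $a=\mathbb E\log(1/p_r(T_1))\ge h(r)$. Then $H(T_1,T_2)=3a-h(3r)$ and $D(T_1\|p_r)=a-H(T_1)$. Hence
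$$0\le I(T_1;T_2)+2D(T_1\|p_r)=h(3r)-a\le n/L.$$
In particular $H(T_1)\le a\le0.6n$. By symmetry, Lemma 2.1 and (2.5), some coset $S_0$ of a subgroup $K$ satisfies
$$\log|K|+C_0\log\frac1{p_r(S_0)}\le0.6n+O(n/L)\le0.7n,$$
provided $L$ is large enough.

We have $\|(\pi_K\mu)^{*r}\|_\infty\ge p_r(S_0)$. Apply Theorem 4 in $G/K$, and let $S$ be the preimage of the resulting coset. Then
$$\log|S|+r\log\frac1{\mu(S)}\le0.7n.$$
Since $r=\Omega(k)$, the lemma follows. ∎

*Proof of Theorem 1.* Put $n=\log|G|$ and $t=\log(1/\varepsilon)$. The cases $n=0$ and $t=0$ are immediate. We use induction on $|G|$. Choose a small constant $c_1>0$, and then a much smaller $c_2>0$.

**Case 1: $nt\le c_1$.** For independent copies $\zeta,\zeta'$ of $\chi(x)$, we have
$$\mathbb E|\zeta-\zeta'|^2\le2(1-e^{-2t})\le4t.$$
These variables are $q$th roots of unity, so some $z$ satisfies $\Pr(\chi(x)\ne z)=O(t)$. Let
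$$A=\big\{x:\nu\{\chi:\chi(x)\ne z\}\le\sqrt{t/n}\big\}.$$
Then $\mu(A)\ge1-O(\sqrt{nt})$.

Choose $x_0,\dots,x_r\in A$, with $r+1=O(n)$, such that the differences $x_i-x_0$ generate the same subgroup as $A-x_0$. Let $B$ consist of the characters equal to $z$ at every $x_i$. Then $\chi(x)=z$ on $A\times B$, and $\nu(B)\ge1-O(\sqrt{nt})$. This suffices when $c_1$ is small.

**Case 2: $t\ge c_2n$.** Take a heaviest atom of each measure. The product of their masses is at least $e^{-2n}\ge e^{-O(\sqrt{nt})}$.

**Case 3: $nt>c_1$ and $t<c_2n$.** By the choice of $c_2$, both $n$ and $n/t$ are as large as we need. Choose $z$ with $|z|=1$ and $\operatorname{Re}(z\,\mathbb E\chi(x))\ge e^{-t}$. Let
$$A_0=\{x:\operatorname{Re}(z\,\mathbb E_{\chi\sim\nu}\chi(x))\ge e^{-1.1t}\}.$$
Then
$$\mu(A_0)\ge\frac{e^{-t}-e^{-1.1t}}{1-e^{-1.1t}}\ge\frac{e^{-t}}{11}.$$
Let $\mu_0$ be $\mu$ conditioned on $A_0$, and put $t'=1.21t$. In the same way,
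$$B_0=\{\chi:\operatorname{Re}(z\,\widehat{\mu_0}(\chi))\ge e^{-t'}\}$$
has $\nu(B_0)\ge e^{-1.1t}/11$. Let $\nu_0$ be $\nu$ conditioned on $B_0$.

Take $k=\lfloor\sqrt{n/(20t')}\rfloor\ge k_0$ and $p=(\mu_0*\check\mu_0)^{*k}$. We have
$$\mathbb E_{x\sim p}\widehat{\nu_0}(x)=\mathbb E_{\chi\sim\nu_0}|\widehat{\mu_0}(\chi)|^{2k}\ge e^{-2kt'}.$$
Jensen's inequality, the bound $p\le p(0)$ and Parseval's identity give
$$e^{-n/5}\le e^{-4k^2t'}\le\mathbb E_{x\sim p}|\widehat{\nu_0}(x)|^{2k}\le e^n\|\mu_0^{*k}\|_2^2\,\|\nu_0^{*k}\|_2^2.$$

So Lemma 5.1 applies to $\mu_0$ or to $\nu_0$. The resulting coset generates a subgroup $V$ with
$$\log|V|\le0.7n+\log q\le0.8n.$$
This subgroup has mass at least $e^{-O(\sqrt{nt})}$ under the corresponding measure.

If $V\le G$, condition $\mu_0$ on $V$, and push $\nu$ forward to $\widehat V$ by restriction of characters. By the definition of $A_0$, this pair has bias at least $e^{-t'}$. If $V\le\widehat G$, condition $\nu_0$ on $V$, and push $\mu_0$ forward to $\widehat V$. By the definition of $B_0$, the bias is again at least $e^{-t'}$.

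In either case, apply the induction hypothesis to $V$ and pull the rectangle back. The conditionings cost $O(1+t+\sqrt{nt})=O(\sqrt{nt})$ in the logarithm of its measure. Hence
$$\log\frac1{\mu(A)\nu(B)}\le O(\sqrt{nt})+C\sqrt{0.8\cdot1.21\,nt}.$$
Since $0.8\cdot1.21<1$, this is at most $C\sqrt{nt}$ for large $C$. ∎

## 6. Bogolyubov's theorem

We use the following consequence of Theorem 4. It is a form of Chang's lemma in which the size of the subgroup does not depend on the spectral threshold.

**Proposition 6.1.** *There is an integer $C_1\ge1$ with the following property. Let $\sigma$ be a measure on $G$ and put $\phi=|\widehat\sigma|^2$. Suppose $\sum_\chi\phi(\chi)\le e^D$, where $D\ge1$. Then every $w:\widehat G\to[0,\infty)$ satisfies*
$$\sum_\chi w(\chi)\phi(\chi)^{C_1}\le2\max_{\substack{V\le\widehat G\\ \log|V|\le C_1D}}\ \sum_{\chi\in V}w(\chi).$$

*Proof.* Let $u=e^{-s}\in(0,1)$, and let $\mu$ be any measure supported on $\{\phi\ge u\}$. The measure $\tau=\sigma*\check\sigma$ is bounded by $e^D/|G|$, and $\mathbb E_\tau\widehat\mu=\mathbb E_\mu\phi\ge u$. So, for every $k\ge1$,
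$$u^{2k}\le\mathbb E_\tau|\widehat\mu|^{2k}\le e^D\|\mu^{*k}\|_2^2\le e^D\|\mu^{*k}\|_\infty.$$

If $s>D$, the case $k=1$ gives an atom of mass at least $u^3$. If $s\le D$, take $k=\lceil D/s\rceil$. Then $D+2ks\le\min(5D,3ks)$, and Theorem 4 gives a coset of size at most $e^{5C_0D}$ and mass at least $u^{3C_0}$.

In both cases, pass to the generated subgroup, which multiplies the size by at most $q$. For some integer $C'\ge1$ depending only on $q$, we obtain $V$ with $\log|V|\le C'D$ and $\mu(V)\ge u^{C'}$.

Put $C_1=2C'$, and let $\Lambda$ be the maximum in the statement. Taking $\mu$ proportional to $w$ on $\{\phi\ge u\}$ shows that $\sum_{\phi(\chi)\ge u}w(\chi)\le\Lambda u^{-C'}$. Thus
$$\sum_\chi w(\chi)\phi(\chi)^{2C'}\le\int_0^12C'u^{2C'-1}\,\Lambda u^{-C'}\,du=2\Lambda.\qquad∎$$

*Proof of Theorem 2.* Put $b=\max(b_0,d^{1/j})$ and $K=C_1b$. Here the constant $b_0\ge2$ is large enough that $q^{1/K}\le5/4$.

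As in Kelley and Meka [9], we first pass to a coset on which $A$ has no efficient density increment. Choose a coset $x+G_0$ maximizing
$$\frac{|A\cap(x+G_0)|}{|G_0|}\,[G:G_0]^{-1/K}.$$
Comparison with $G$ shows that $\log[G:G_0]\le Kd$, and that $A_0=(A-x)\cap G_0$ has density at least $\alpha$ in $G_0$.

Let $\sigma$ be uniform on $A_0$, and put $\phi=|\widehat\sigma|^2$ on $\widehat{G_0}$. By Parseval, $\sum\phi\le e^d$. By maximality, a coset of index $r$ in $G_0$ has $\sigma$-mass at most $r^{1/K-1}$. For any subgroup $U\le\widehat{G_0}$, Parseval's identity on $G_0/U^\perp$ therefore gives
$$\sum_{\chi\in U}\phi(\chi)\le|U|^{1/K}.\tag{6.1}$$
Taking $U$ cyclic shows that $\phi(\chi)\le1/4$ for every $\chi\ne1$.

For $i\ge0$, define
$$E_i=\max_{\substack{U\le\widehat{G_0}\\ \log|U|\le C_1b^i}}\ \sum_{\chi\in U\setminus\{1\}}\phi(\chi)^{1+iC_1}.$$
By (6.1), $E_0\le e^{1/b}-1\le1$.

If $\log|U|\le C_1b^{i+1}$, then (6.1) gives $\sum_U\phi\le\exp(b^i)$. Apply Proposition 6.1 on $G_0/U^\perp$, with $D=b^i$ and $w=\phi^{1+iC_1}1_{\chi\ne1}$. This gives $E_{i+1}\le2E_i$, so $E_j\le2^j$.

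One more application, on $G_0$ with $D=b^j\ge d$, gives
$$\sum_{\chi\ne1}\phi(\chi)^{1+(j+1)C_1}\le2^{j+1}.$$
Put $m=1+(j+1)(C_1+1)$. Since $\phi\le1/4$ off the trivial character,
$$\sum_{\chi\ne1}\phi(\chi)^m\le2^{-(j+1)}<1.$$
By Fourier inversion, $(\sigma*\check\sigma)^{*m}$ is positive everywhere on $G_0$. Hence $G_0\subseteq mA-mA$, and the same holds for every larger $m$. Finally, $m=O(j)$ and $Kd=O(d^{1+1/j})$. ∎

## 7. Matching vector families

We combine Theorem 1 with the rank-halving argument of [11, 3, 17].

For a matrix $P$ over $\mathbb Z/q\mathbb Z$, let $r(P)$ be the logarithm of the size of the group generated by its rows. This quantity is subadditive. It does not increase when rows and columns are selected, even with repetition. For a block triangular matrix, it is at least the sum of its values on the two diagonal blocks.

*Proof of Theorem 3.* For a nonempty index set $T\subseteq[K]$ and $a\in\mathbb Z/q\mathbb Z$, put
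$$P_a[T]=(a\langle u_i,v_j\rangle)_{i,j\in T},\qquad r_a(T)=r(P_a[T])\le n\log q.$$
We claim that, if $|T|\ge2q$, there are $a$ and a nonempty $T'\subseteq T$ with
$$r_a(T)>0,\qquad r_a(T')\le\tfrac34r_a(T),\qquad |T'|\ge e^{-O(\sqrt{r_a(T)})}|T|.\tag{7.1}$$

Let $\zeta$ be a primitive $q$th root of unity. The matching property gives
$$\sum_a\mathbb E_{i,j\in T}\zeta^{a\langle u_i,v_j\rangle}=q/|T|\le1/2.$$
Every term with $r_a(T)=0$ equals $1$, and $a=0$ gives such a term. So some $a$ with $r_a(T)>0$ has a term of modulus at least $1/(2q)$. Write $P=P_a[T]$ and $r=r_a(T)\ge\log2$.

If $r<2\log q$, then $P$ has fewer than $q^2$ distinct rows. Let $T'$ index a largest class of equal rows. For $i,j\in T'$ we have $P_{ij}=P_{jj}=0$, so (7.1) holds.

Suppose $r\ge2\log q$. Apply Theorem 1 to the row group of $P$. Take $\mu$ to be the law of a uniformly indexed row, and $\nu$ the law of the character $x\mapsto\zeta^{x_j}$ for uniform $j\in T$. We obtain $R,C\subseteq T$, each of size at least $e^{-O(\sqrt r)}|T|$, with $P[R,C]$ constant. The matrix
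$$\begin{pmatrix}P[R,R]&P[R,C]\\P[C,R]&P[C,C]\end{pmatrix}$$
becomes block triangular after subtracting a matrix whose row group has size at most $q$. Thus
$$r_a(R)+r_a(C)\le r+\log q\le3r/2.$$
One of $R,C$ therefore satisfies (7.1).

Start with $T=[K]$ and iterate (7.1). Each step decreases $\sum_a\sqrt{r_a(T)}$, and decreases $\log|T|$ by at most a constant times as much. The process stops with $|T|<2q$. Hence $\log K\le\log(2q)+O(q\sqrt{n\log q})=O(\sqrt n)$. ∎
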